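# Dimension-free coupling of exponential martingales and its applications to asymptotic equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple a vector martingale driven by a uniformly ergodic Markov chain with a Gaussian vector so that all its conjugate measures are approximated at once in total variation. The error does not depend on the dimension. It follows that a large class of nonparametric Markov models, with an unknown function of $d$ variables and smoothness $\beta$, is asymptotically equivalent to Gaussian white noise as soon as $\beta>d/2$. For nonparametric autoregression we show that this condition is necessary and sufficient; the known sufficient condition was $\beta>5/2$ for $d=1$. Further applications concern multidimensional diffusions, transition densities and multivariate densities.

## 1 Introduction

Consider the sum $S_n$ of $n$ independent copies of a centered random variable with unit variance and a finite exponential moment. Cramér [7] estimated its tails by passing to the conjugate measure, whose density is proportional to $e^{\lambda S_n}$. This gives
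$$
\ln\frac{\mathbf P(S_n>x\sqrt n)}{1-\Phi(x)}=O\Big(\frac{1+x^3}{\sqrt n}\Big),\qquad 0\le x=o(\sqrt n).
$$
For martingales, the conjugate measure is defined by an exponential martingale; see Grama and Haeusler [16]. Fan, Grama and Liu [11] reached the range $x=o(\sqrt n)$ under a one-sided conditional moment condition. Following Mason and Zhou [23], they deduced a quantile coupling inequality for martingales. For recent results on weakly dependent sums, see Jirak [20].

Such couplings are the basic tool in the theory of asymptotic equivalence, which asks when a statistical model can be replaced by Gaussian white noise in all decision problems with bounded loss. For independent data and an unknown function of one variable with Hölder exponent $\beta$, equivalence holds when $\beta>1/2$. This is due to Brown and Low [5] for Gaussian regression, to Nussbaum [24] for densities (see also [4]), and to Grama and Nussbaum [18] for non-Gaussian regression. It fails for $\beta=1/2$ by Brown and Zhang [6]. Reiß [26] obtained the condition $\beta>d/2$ for Gaussian regression in $d$ variables.

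For dependent data the score is a martingale, and much less is known. The exponent $1/2$ has been reached in models with a special structure, such as scalar diffusions [8] and stationary Gaussian sequences [15]. For the autoregression
$$
\eta_i=f(\eta_{i-1},\dots,\eta_{i-d})+\varepsilon_i \tag{1.1}
$$
with $d=1$ and general errors, Grama and Neumann [17] used the Skorokhod embedding in place of quantile coupling and needed $\beta>5/2$. To our knowledge this condition has not been lowered since. For multidimensional diffusions, Dalalyan and Reiß [9] needed more smoothness than $d/2$ in high dimension.

The difficulty is that on the relevant parameter sets the measures are asymptotically singular. A single coupling must therefore be accurate under every conjugate measure. For independent data this is achieved by cutting the sample space into independent cells, which is not possible for a Markov chain.

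In this paper we construct such a coupling (Theorem 2.1). We deduce a general equivalence theorem for Markov observations under the condition $\beta>d/2$ (Theorems 2.2 and 2.3). In particular, *the model (1.1) is asymptotically equivalent to white noise if and only if $\beta>d/2$* (Theorem 3.1).

Our construction transports the law of the martingale to a Gaussian law along a flow. Bounding the velocity of such a flow by Gaussian integration by parts is an idea from the work of Bonis [3] and Fang and Koike [12] on Wasserstein distances. Related couplings are given in [10] and, for martingales, in [13]. Those results concern the original measure and depend on the dimension. Here the velocity is chosen through an anisotropic Ornstein–Uhlenbeck semigroup, and it is estimated in one direction at a time, under the conjugate measure belonging to that direction.

The main results are stated in Section 2 and the applications in Section 3. Section 4 contains preliminary lemmas, and Sections 5–8 contain the proofs.

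We write $|\cdot|$ for the Euclidean norm of vectors and tensors, $\|\cdot\|$ for the operator norm, and $\mathrm{TV}(P,Q)=\sup_B|P(B)-Q(B)|$. The letters $c,C$ denote positive constants depending only on the constants in the hypotheses. Throughout, $n\ge3$.

## 2 Main results

### 2.1 Coupling of exponential martingales

Let $K$ be a Markov kernel on a Polish space $E$, and let $\xi:E\times E\to\mathbf R^D$ be measurable. We use the following conditions.

**(A1)** There is an integer $m_0$ such that $\mathrm{TV}(K^{m_0}(x,\cdot),K^{m_0}(x',\cdot))\le1/2$ for all $x,x'$.

Under $\mathbf P$, let $X_0,\dots,X_n$ be the stationary chain, with invariant law $\pi$ and natural filtration $(\mathcal F_i)$. Put $\xi_i=\xi(X_{i-1},X_i)$, $S_n=\sum_{i=1}^n\xi_i$ and $\Sigma=\mathbf E\,\xi_1\xi_1^{\top}$.

**(A2)** We have $|\xi|\le1$ and $\int\xi(x,y)K(x,dy)=0$ for all $x$. Moreover, $\Gamma$ is a symmetric nonnegative definite matrix with $\|\Sigma-\Gamma\|\le n^{-2}$.

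One may take $\Gamma=\Sigma$; the tolerance is convenient after a truncation. For $v\in\mathbf R^D$, define the exponential martingale and the conjugate measure by
$$
Z_n(v)=\prod_{i=1}^n\frac{e^{\langle v,\xi_i\rangle}}{\mathbf E[e^{\langle v,\xi_i\rangle}|\mathcal F_{i-1}]},\qquad d\mathbf P_v=Z_n(v)\,d\mathbf P .
$$
Set
$$
\gamma(v)=\sup_{x}\ \sup_{|g|\le1}\Big(\int\langle g(\Gamma)v,\xi(x,y)\rangle^4K(x,dy)\Big)^{1/4},
$$
where $g$ runs over real functions on the spectrum of $\Gamma$. Clearly $\gamma(v)\le|v|$.

**Theorem 2.1.** *Assume (A1) and (A2). The chain and a Gaussian vector $G\sim N(0,n\Gamma)$ can be defined on one probability space so that, for all $v\in\mathbf R^D$,*
$$
\mathbf E\Big|Z_n(v)-\exp\Big\{\langle v,G\rangle-\frac n2\langle v,\Gamma v\rangle\Big\}\Big|\le C(\ln n)^4\big(|v|+\sqrt n\,\gamma(v)^2\big). \tag{2.1}
$$
*The coupling does not depend on $v$, and $C$ depends only on $m_0$.*

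The conditional covariances of the $\xi_i$ may be random and degenerate. For $D=1$ and $v=x/\sqrt n$, the bound is at most $C(\ln n)^4(x+x^2)/\sqrt n$. It thus remains small far into the region of moderate deviations, where $\mathbf P_v$ is nearly singular with respect to $\mathbf P$.

### 2.2 Asymptotic equivalence

For experiments $\mathcal E=(P_f)$ and $\mathcal G=(Q_f)$ indexed by $f\in\Theta$, let $\Delta(\mathcal E,\mathcal G;\Theta)$ be their Le Cam distance [21]. It is the larger of $\inf_M\sup_{f\in\Theta}\mathrm{TV}(P_fM,Q_f)$ and the same quantity with the roles exchanged, where $M$ runs over Markov kernels. Passing to a sufficient statistic does not change $\Delta$.

Let $\Theta$ be a bounded subset of the Hölder space $C^\beta([0,1]^d;\mathbf R^{d'})$, and put $\Theta(g,r)=\{f\in\Theta:\|f-g\|_\infty\le r\}$. For a positive function $J$, let $\mathcal W[J]$ be the white noise experiment
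$$
dY(t)=f(t)\,dt+J(t)^{-1/2}dW(t),\qquad t\in[0,1]^d .
$$
Let $(K_f)_{f\in\Theta}$ be Markov kernels with invariant laws $\pi_f$. The experiment $\mathcal E_n$ consists of observing the stationary chain $X_0,\dots,X_n$. The following conditions are required with constants that are uniform over $\Theta$.

**(B1)** The kernels $K_f$ satisfy (A1).

**(B2)** For each $f$ there is a linear map $u\mapsto s_{f,u}(x,y)$, defined on bounded Borel functions $u:[0,1]^d\to\mathbf R^{d'}$, such that
$$
\int s_{f,u}(x,y)K_f(x,dy)=0,\qquad \mathbf E_f\,s_{f,u}(X_0,X_1)^2=\int|u|^2J_f\,dt .
$$
Here $c_*\le J_f\le C$ for some $c_*>0$, and $\|J_f-J_g\|_\infty\le C\|f-g\|_\infty$. For every $k\ge2$ and every finite family $(u_l)$,
$$
\sup_x\Big\|\Big(\sum_l s_{f,u_l}^2\Big)^{1/2}\Big\|_{L^k(K_f(x,\cdot))}\le C_k\Big\|\Big(\sum_l|u_l|^2\Big)^{1/2}\Big\|_\infty . \tag{2.2}
$$

**(B3)** For $f,g\in\Theta$ and all $x$, we have $K_g(x,\cdot)\ll K_f(x,\cdot)$ and
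$$
\big\|(dK_g/dK_f)^{1/2}-1-\tfrac12s_{f,g-f}\big\|_{L^2(K_f(x,\cdot))}\le C\|g-f\|_\infty^2 .
$$

Thus $s_{f,u}$ is the score in the direction $u$, and $J_f$ is the density of the Fisher information.

**Theorem 2.2.** *Assume (B1)–(B3) and $\beta>d/2$. For all $\epsilon>0$, $f_0\in\Theta$ and $n^{-1}\le r\le1$,*
$$
\Delta\big(\mathcal E_n,\mathcal W[nJ_{f_0}];\Theta(f_0,r)\big)\le C_\epsilon\,n^\epsilon\big(r^{1-d/(2\beta)}+\sqrt n\,r^2\big).
$$
*The same bound holds if the chain starts from a known point.*

The bound tends to zero for $r=n^{-1/4-\delta}$ with $0<\delta\le3/4$. For small $\delta$ this radius exceeds the estimation rate $r_n=n^{-\beta/(2\beta+d)}$, precisely because $\beta>d/2$. This leads to a global statement under one more condition.

**(B4)** There are estimators $\hat f_n$ in $\mathcal E_n$ with $\sup_f\mathbf P_f(\|\hat f_n-f\|_\infty>n^\epsilon r_n)\le C_\epsilon/n$ for every $\epsilon>0$.

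Since $J_f$ is unknown, the global Gaussian experiment $\mathcal G_n$ has two stages.

1. Observe $\mathcal W[c_*n/4]$, and compute from it an estimator $\tilde f$ with finitely many values in $\Theta$ and the accuracy in (B4). A piecewise polynomial projection estimator, moved to a finite $r_n$-net of $\Theta$, will do.
2. Observe $\mathcal W[nJ_{\tilde f}-c_*n/4]$, with independent noise.

**Theorem 2.3.** *Assume (B1)–(B4) and $\beta>d/2$. For every $\epsilon>0$,*
$$
\Delta(\mathcal E_n,\mathcal G_n;\Theta)\le C_\epsilon\,n^{-\frac{2\beta-d}{4\beta+2d}+\epsilon}.
$$

For $d=1$ and $\beta\le1$, this exponent agrees with the sharp one found by Ray and Schmidt-Hieber [25] for Poisson observations.

## 3 Applications

### 3.1 Nonparametric autoregression

Consider (1.1), with state $X_i=(\eta_i,\dots,\eta_{i-d+1})$. Outside $[0,1]^d$, the function $f$ equals a known bounded function. On $[0,1]^d$ it belongs to a ball $\Theta$ of $C^\beta$ centered at $0$.

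The errors are i.i.d. and centered, with a known positive density $q$. We assume that $\sqrt q$ belongs to the Sobolev space $H^2(\mathbf R)$, and that $\varepsilon_1$ and $(q'/q)(\varepsilon_1)$ have moments of all orders. Put $I(q)=\int q'^2/q$. We also write $\pi_f$ for the invariant density.

**Theorem 3.1.**

[i] *If $\beta>d/2$, the conclusions of Theorems 2.2 and 2.3 hold with $J_f=I(q)\pi_f$.*

[ii] *If $0<\beta\le d/2$, then for every $J$ bounded away from zero,*
$$
\liminf_{n\to\infty}\Delta\big(\mathcal E_n,\mathcal W[nJ];\Theta(0,n^{-1/2})\big)>0 .
$$
*The same is true with $\mathcal G_n$ in place of $\mathcal W[nJ]$.*

Regression with errors of density $q$ and an i.i.d. design of density $\pi_{f_0}$ satisfies (B1)–(B3), with information $I(q)\pi_{f_0}$. Hence autoregression is locally equivalent to this regression model for $\beta>d/2$. This is the form of the problem studied in [17].

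### 3.2 Diffusions

Let $\mathcal E_n$ consist of observing on $[0,n]$ the stationary solution of $dx_t=f(x_t)dt+dw_t$ on the torus $\mathbf R^d/\mathbf Z^d$. Let $\Theta$ be a bounded set of periodic vector fields in $C^\beta$, and let $\pi_f$ be the invariant density.

**Theorem 3.2.** *If $\beta>d/2$, the conclusions of Theorems 2.2 and 2.3 hold with $J_f=\pi_f$.*

The drift need not be a gradient. On the other hand, we do not treat the noncompact setting of [9].

### 3.3 Transition densities and densities

In this subsection, $\Theta$ is a bounded subset of $C^\beta$ whose elements are bounded below by a positive constant.

**Theorem 3.3.**

[i] *Let $\Theta$ consist of transition densities $f(x,y)$ on $[0,1]^d\times[0,1]^d$, with invariant densities $\pi_f$. If $\beta>d$, then observing $n$ steps of the stationary chain is asymptotically equivalent to $\mathcal G_n$, with $J_f(x,y)=\pi_f(x)/f(x,y)$.*

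[ii] *Let $\Theta$ consist of probability densities on $[0,1]^d$. If $\beta>d/2$, then an i.i.d. sample of size $n$ is asymptotically equivalent to*
$$
dY(t)=\sqrt{f(t)}\,dt+\frac1{2\sqrt n}\,dW(t). \tag{3.1}
$$

Part [ii] extends Nussbaum's theorem to every dimension.

## 4 Preliminary lemmas

Assume (A1) and (A2). Choose an integer $m\asymp\ln n$ such that $(3/4)^{\lfloor m/m_0\rfloor}\le n^{-4}$, and put $a=2m+1$. The left side of (2.1) is at most $2$. So, writing $\gamma=\gamma(v)$, we may assume that
$$
a|v|\le c_0,\qquad \sqrt n\,\gamma^2\le1, \tag{4.1}
$$
where $c_0\le1$ is a small constant.

By *window $i$* we mean the variables $X_j$ with $i-m-1\le j\le i+m$ and $0\le j\le n$. For a random vector $T$, put $\mathrm{Var}\,T=\mathbf E|T-\mathbf ET|^2$. Norms $\|\cdot\|_k$ refer to $\mathbf P$. Let $\mathbf Q_v$ be the probability measure with density proportional to $e^{\langle v,S_n\rangle}$ with respect to $\mathbf P$.

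**Lemma 4.1.** *Assume (4.1).*

[i] *We have $\|d\mathbf Q_v/d\mathbf P_v-1\|_{L^2(\mathbf P_v)}\le C\sqrt n\,\gamma^2$.*

[ii] *There are random variables $0\le L_i\le C$ with $\|L_i-1\|_4\le Ca\gamma$ such that, for every vector function $T$ of window $i$,*
$$
|\mathbf E_vT-\mathbf E[L_iT]|\le2n^{-4}\sup|T| .
$$

[iii] *If $T_i$ is a vector function of window $i$ and $|T_i|\le M$ for all $i$, then*
$$
\mathrm{Var}_v\sum_iT_i\le Cna\max_i\|T_i\|_2^2+Cn^{-2}M^2 .
$$

**Proof.** Under $\mathbf P_v$ the chain starts from $\pi$ and has the kernel
$$
K_v(x,dy)=e^{\langle v,\xi(x,y)\rangle-\psi(x)}K(x,dy),\qquad \psi(x)=\ln\int e^{\langle v,\xi(x,y)\rangle}K(x,dy).
$$
By (A2), we have $0\le\psi\le\gamma^2$ and $\mathrm{TV}(K_v(x,\cdot),K(x,\cdot))\le C|v|$. For small $c_0$, the kernel $K_v$ therefore satisfies (A1) with $3/4$ in place of $1/2$. Hence
$$
\mathrm{TV}(K_v^m(x,\cdot),K_v^m(x',\cdot))\le n^{-4}. \tag{4.2}
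$$

[i] We have $d\mathbf Q_v/d\mathbf P_v=e^\Psi/\mathbf E_ve^\Psi$, where $\Psi=\sum_{i<n}\psi(X_i)$. By the geometric contraction of $K_v$, the Doob martingale of $\Psi$ under $\mathbf P_v$ has increments bounded by $C\gamma^2$. The inequalities of Azuma and Jensen give
$$
\mathbf E_v(d\mathbf Q_v/d\mathbf P_v)^2\le\mathbf E_ve^{2(\Psi-\mathbf E_v\Psi)}\le e^{Cn\gamma^4}.
$$
This proves [i].

[ii] Let $L_i$ be the product of the factors of $Z_n(v)$ with indices in $[i-2m,i+m]$. Then $|\ln L_i|\le Ca|v|$ and $\|\ln L_i\|_4\le Ca\gamma$, which gives the bounds on $L_i$.

Under both $\mathbf P_v$ and $L_i\mathbf P$, the chain evolves by $K_v$ from time $\max(0,i-2m-1)$ to the end of the window. If that time is $0$, the two laws of the window coincide. Otherwise they differ by at most $n^{-4}$ in total variation, by (4.2).

[iii] If $|i-j|>3m$, the covariance of $T_i$ and $T_j$ is at most $2n^{-4}M^2$, by (4.2). For the other pairs, use the Cauchy–Schwarz inequality and apply [ii] to $|T_i|^2$. ∎

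**Lemma 4.2.** *Let $\bar\xi_i$ be the conditional expectation of $\xi_i$, under $\mathbf P$, given all $X_j$ with $j\le i-m-1$ or $j\ge i+m$. Then $\bar\xi_i$ is a function of window $i$, and $\|\bar\xi_i\|_2^2\le4n^{-4}$.*

**Proof.** By the Markov property, $\bar\xi_i$ is a function of $X_{i-m-1}$ and $X_{i+m}$; a variable with index outside $[0,n]$ is omitted. By (4.2) with $v=0$, the joint law of $X_{i-m-1}$, $(X_{i-1},X_i)$ and $X_{i+m}$ is within $2n^{-4}$ of the product of the three marginals. Under this product, $\langle\xi_i,\bar\xi_i\rangle$ has mean zero. Hence $\|\bar\xi_i\|_2^2=\mathbf E\langle\xi_i,\bar\xi_i\rangle\le4n^{-4}$. ∎

We also use the superposition principle [1, Theorem 8.2.1].

**Lemma 4.3.** *Let $(\mu_\theta)_{0\le\theta\le1}$ be a weakly continuous family of probability measures on $\mathbf R^D$. Let $b_\theta$ be a Borel vector field with $\int_0^1\int|b_\theta|^2d\mu_\theta\,d\theta<\infty$. Suppose that*
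$$
\frac d{d\theta}\int F\,d\mu_\theta=\int\langle b_\theta,\nabla F\rangle\,d\mu_\theta\qquad\text{for all }F\in C_c^\infty .
$$
*Then there is a random absolutely continuous path $\omega$ such that $\omega_\theta$ has law $\mu_\theta$ for every $\theta$, and $\omega_\theta'=b_\theta(\omega_\theta)$ for almost every $\theta$.*

Finally, we recall some facts on Hermite expansions. For $x,y,z\in\mathbf R^D$, put
$$
e_y(z)=e^{\langle y,z\rangle-|y|^2/2},\qquad h_{x,y}(z)=\frac d{ds}\Big|_{s=0}e_{y+sx}(z)=\big(\langle x,z\rangle-\langle x,y\rangle\big)e_y(z).
$$
For a tensor $T$ of order $k$, let $I_k(T)$ be its contraction with the $k$th Hermite tensor. Under the standard Gaussian measure, the $I_k$ of different orders are orthogonal, and $\mathbf EI_k(T)^2\le k!\,|T|^2$. Moreover,
$$
e_y=\sum_{k\ge0}\frac{I_k(y^{\otimes k})}{k!},\qquad h_{x,y}=\sum_{k\ge1}\frac{k\,I_k(x\otimes y^{\otimes(k-1)})}{k!}. \tag{4.3}
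$$

## 5 Proof of Theorem 2.1

The theorem follows from two propositions. The first identifies the velocity of an interpolation between the martingale and a Gaussian vector. The second estimates this velocity under the conjugate measures.

### 5.1 The interpolation

Let $\mathcal N$ be a standard Gaussian vector in $\mathbf R^D$, independent of the chain. For $\theta\in[0,1]$, set
$$
A=a^2I+n(1-\theta^2)\Gamma,\qquad\Lambda=A^{-1},\qquad U_\theta=\theta S_n+A^{1/2}\mathcal N,
$$
$$
Y_i=\sum_{|j-i|\le m}\xi_j,\qquad x_i=\Lambda^{1/2}\xi_i,\qquad y_i=-\theta\Lambda^{1/2}Y_i .
$$
Martingale differences are orthogonal, so
$$
\mathbf E\,x_iy_i^\top=-\theta\Lambda^{1/2}\Sigma\Lambda^{1/2}. \tag{5.1}
$$
Define the random function
$$
R(z)=\sum_{i=1}^n\Big\{\langle x_i,z\rangle-h_{x_i,y_i}(z)+\mathbf E\big[\langle x_i,z\rangle\langle y_i,z\rangle-\langle x_i,y_i\rangle\big]\Big\}.
$$
It has mean zero under the standard Gaussian measure.

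Let $\mathcal P_t$ be the Ornstein–Uhlenbeck semigroup with generator $\mathcal L=\mathrm{tr}(\Lambda\nabla^2)-\langle\Lambda z,\nabla\rangle$. It preserves the standard Gaussian measure, and $\mathcal P_te_y=e_{e^{-t\Lambda}y}$. By differentiation in $y$, it follows that $\mathcal P_tR$ is obtained from $R$ by replacing $x_i,y_i$ with $e^{-t\Lambda}x_i,e^{-t\Lambda}y_i$. Put
$$
V_\theta=\int_0^\infty\Lambda^{1/2}\nabla\mathcal P_tR(\mathcal N)\,dt+\sum_{i=1}^n\bar\xi_i\,e_{y_i}(\mathcal N)+\theta n(\Sigma-\Gamma)\Lambda^{1/2}\mathcal N . \tag{5.2}
$$
For fixed $n$ and $D$, the integrand decays exponentially in every $L^k$. Thus all moments of $V_\theta$ are bounded uniformly in $\theta$.

**Proposition 5.1.** *For $F\in C_c^\infty(\mathbf R^D)$,*
$$
\frac d{d\theta}\mathbf EF(U_\theta)=\mathbf E\langle V_\theta,\nabla F(U_\theta)\rangle .
$$

**Proof.** Differentiation gives
$$
\frac d{d\theta}\mathbf EF(U_\theta)=\sum_i\mathbf E\langle\xi_i,\nabla F(U_\theta)\rangle-\theta n\,\mathbf E\,\mathrm{tr}\big(\Gamma\nabla^2F(U_\theta)\big). \tag{5.3}
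$$
Given the chain, put $\phi(z)=F(\theta S_n+A^{1/2}z)$.

The sum $S_n-Y_i$ depends only on the conditioning variables in Lemma 4.2. Therefore $\mathbf E\langle\xi_i-\bar\xi_i,\nabla F(U_\theta-\theta Y_i)\rangle=0$. Subtracting $\theta Y_i$ from $U_\theta$ amounts to shifting $\mathcal N$ by $y_i$. By the Cameron–Martin formula,
$$
\mathbf E\big[\langle\xi_i-\bar\xi_i,\nabla F(U_\theta)\rangle e_{y_i}(\mathcal N)\big]=0 .
$$
Consequently,
$$
\mathbf E\langle\xi_i,\nabla F(U_\theta)\rangle=\mathbf E\big[\langle x_i,\nabla\phi(\mathcal N)\rangle(1-e_{y_i}(\mathcal N))\big]+\mathbf E\big\langle\bar\xi_ie_{y_i}(\mathcal N),\nabla F(U_\theta)\big\rangle .
$$
By Gaussian integration by parts, the first term on the right equals $\mathbf E[\phi(\mathcal N)(\langle x_i,\mathcal N\rangle-h_{x_i,y_i}(\mathcal N))]$.

In the last term of (5.3), write $\Gamma=\Sigma-(\Sigma-\Gamma)$. For the part containing $\Sigma$, integrate by parts twice and use (5.1); this produces the expectations in the definition of $R$. For the other part, integrate by parts once; this produces the last term of (5.2).

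It remains to rewrite $\mathbf E[\phi(\mathcal N)R(\mathcal N)]$. Since $R=-\int_0^\infty\mathcal L\mathcal P_tR\,dt$, we have
$$
\mathbf E[\phi(\mathcal N)R(\mathcal N)]=\int_0^\infty\mathbf E\langle\nabla\phi(\mathcal N),\Lambda\nabla\mathcal P_tR(\mathcal N)\rangle\,dt .
$$
As $\nabla\phi(\mathcal N)=A^{1/2}\nabla F(U_\theta)$, this gives the first term of (5.2). ∎

### 5.2 The velocity under a conjugate measure

Fix $v$ satisfying (4.1), and fix $\theta$. Put
$$
\mu=A^{1/2}v,\qquad\kappa=\frac1{a^2+n(1-\theta^2)} .
$$
Let $\mathbf P_*$ be the measure under which the chain has law $\mathbf P_{\theta v}$ and $\mathcal N=\mu+\mathcal N'$, where $\mathcal N'$ is standard Gaussian and independent of the chain. Lemma 4.1 applies to $\theta v$. We write $\mathrm{sd}_*$ for the standard deviation under $\mathbf P_*$.

**Proposition 5.2.** *We have*
$$
\mathrm{sd}_*\langle v,V_\theta\rangle\le C(\ln n)^3(1+n\kappa)\big(|v|+\sqrt n\,\gamma^2\big).
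$$

**Proof.** We first dispose of the last two terms of (5.2). We have $|y_i|\le1$ and $|\langle y_i,\mu\rangle|\le a|v|\le1$. So $e_{y_i}(\mu+\mathcal N')$ has a bounded second moment, given the chain. By Lemmas 4.1[ii] and 4.2, $\mathbf E_*|\bar\xi_i|^2\le Cn^{-4}$. Together with (A2), this shows that the two terms contribute at most $C|v|$.

The first term of (5.2) contributes at most $\int_0^\infty\mathrm{sd}_*(\Xi_t)\,dt$, where
$$
\Xi_t=\langle\Lambda^{1/2}v,\nabla\mathcal P_tR(\mu+\mathcal N')\rangle .
$$

*Step 1: expansion of $\Xi_t$.* Fix $t$. Suppressing the index $i$, put $p=e^{-t\Lambda}x_i$, $q=e^{-t\Lambda}y_i$, and
$$
\alpha=\langle\Lambda^{1/2}v,p\rangle=\langle\Lambda e^{-t\Lambda}v,\xi_i\rangle,\qquad
\alpha'=\langle\Lambda^{1/2}v,q\rangle=-\theta\langle\Lambda e^{-t\Lambda}v,Y_i\rangle,
$$
$$
\sigma=\langle\mu,p\rangle=\langle e^{-t\Lambda}v,\xi_i\rangle,\qquad
\sigma'=\langle\mu,q\rangle=-\theta\langle e^{-t\Lambda}v,Y_i\rangle .
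$$
We use the identities
$$
\nabla h_{p,q}=p\,e_q+q\,h_{p,q},\qquad e_q(\mu+z)=e^{\sigma'}e_q(z),\qquad h_{p,q}(\mu+z)=e^{\sigma'}\big(\sigma e_q(z)+h_{p,q}(z)\big).
$$
With (4.3), they show that, up to a deterministic constant,
$$
-\Xi_t=\sum_{k\ge0}\frac1{k!}I_k\Big(\sum_iT_{ik}\Big)-I_1\Big(\sum_i\mathbf E[\alpha q+\alpha'p]\Big).
$$
Here the $I_k$ are evaluated at $\mathcal N'$, and
$$
T_{i0}=e^{\sigma'}(\alpha+\alpha'\sigma)-\alpha,\qquad
T_{ik}=e^{\sigma'}\big[(\alpha+\alpha'\sigma)q^{\otimes k}+k\alpha'\,p\otimes q^{\otimes(k-1)}\big]\quad(k\ge1).
$$
Each $T_{ik}$ is a function of window $i$. By orthogonality,
$$
\mathrm{Var}_*\Xi_t\le\sum_{k\ge0}\frac1{k!}\mathrm{Var}_*\sum_iT_{ik}
+\Big|\sum_i\big(\mathbf E_*T_{i1}-\mathbf E[\alpha q+\alpha'p]\big)\Big|^2
+\sum_{k\ge2}\frac1{k!}\Big|\sum_i\mathbf E_*T_{ik}\Big|^2 . \tag{5.4}
$$

*Step 2: elementary bounds.* Let $\rho=\rho_t$ be the maximum of $\lambda e^{-t\lambda}$ over the eigenvalues $\lambda$ of $\Lambda$. Then $\rho\le a^{-2}$, and pointwise
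$$
|p|\le\sqrt\rho,\quad|q|\le a\sqrt\rho\le1,\quad|\alpha|+|\alpha'|\le2a\rho|v|,\quad|\sigma|\le|v|,\quad|\sigma'|\le a|v|\le1. \tag{5.5}
$$
Since $\|\Gamma\|\le2$, we have $\|\Lambda^{1/2}\Gamma\Lambda^{1/2}\|\le2\kappa$. By (A2), it follows that $\|\mathbf Ex_ix_i^\top\|\le C\kappa$. Orthogonality of the $\xi_j$ now gives
$$
\|\mathbf Epp^\top\|\le C\kappa,\quad\|\mathbf Eqq^\top\|\le Ca\kappa,\quad\|\alpha\|_2^2\le C\kappa\rho|v|^2,\quad\|\alpha'\|_2^2\le Ca\kappa\rho|v|^2. \tag{5.6}
$$
The matrices $e^{-t\Lambda}$ and $\rho^{-1}\Lambda e^{-t\Lambda}$ are functions of $\Gamma$ bounded by $1$. So, by the definition of $\gamma$,
$$
\|\alpha\|_4\le\rho\gamma,\quad\|\alpha'\|_4\le a\rho\gamma,\quad\|\sigma\|_4\le\gamma,\quad\|\sigma'\|_4\le a\gamma. \tag{5.7}
$$
In particular, $\|\alpha+\alpha'\sigma\|_2\le C\sqrt{\kappa\rho}\,|v|$, and $|T_{ik}|\le C(k+1)a\rho|v|$ for all $k$.

*Step 3: the variances.* By (5.5)–(5.7),
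$$
\|T_{i0}\|_2\le Ca\rho\gamma^2,\qquad\|T_{ik}\|_2\le Cka\sqrt\kappa\,\rho|v|\quad(k\ge1).
$$
Lemma 4.1[iii] therefore yields
$$
\mathrm{Var}_*\sum_iT_{ik}\le C(k+1)^2a^3\rho^2\big(n\gamma^4+(1+n\kappa)|v|^2\big). \tag{5.8}
$$

*Step 4: the means.* By Lemma 4.1[ii], we may replace $\mathbf E_*T_{ik}$ with $\mathbf E[L_iT_{ik}]$, at a cost of at most $C(k+1)n^{-4}a\rho|v|$.

For $k=1$, we have
$$
\mathbf E[L_iT_{i1}]-\mathbf E[\alpha q+\alpha'p]=\mathbf E\big[\big((L_ie^{\sigma'}-1)\alpha+L_ie^{\sigma'}\alpha'\sigma\big)q\big]+\mathbf E\big[(L_ie^{\sigma'}-1)\alpha'p\big].
$$
For a scalar variable $\chi$, we have $|\mathbf E[\chi q]|\le\|\chi\|_2\|\mathbf Eqq^\top\|^{1/2}$, and likewise for $p$. Also $\|L_ie^{\sigma'}-1\|_4\le Ca\gamma$. By (5.6) and (5.7),
$$
\big|\mathbf E[L_iT_{i1}]-\mathbf E[\alpha q+\alpha'p]\big|\le Ca^2\sqrt\kappa\,\rho\gamma^2. \tag{5.9}
$$

For $k\ge2$, let $\chi$ be a scalar variable and $w$ a bounded random vector. Then
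$$
\big|\mathbf E[\chi\,w\otimes q^{\otimes(k-1)}]\big|\le\|\chi\|_2\,\sup|w|\ \|\mathbf Eqq^\top\|^{1/2}. \tag{5.10}
$$
Indeed, let $B$ be a tensor with $|B|=1$. Since $|q|\le1$, we have $|B(w,q,\dots,q)|\le|w|\,|B(\cdot,\dots,\cdot,q)|$. Moreover, $\mathbf E|B(\cdot,\dots,\cdot,q)|^2\le\|\mathbf Eqq^\top\|$. So (5.10) follows from the Cauchy–Schwarz inequality.

Applying (5.10) with $w=q$ and with $w=p$, we get
$$
|\mathbf E[L_iT_{ik}]|\le Cka^{3/2}\kappa\rho|v|. \tag{5.11}
$$

*Step 5: integration in $t$.* Inserting (5.8), (5.9) and (5.11) in (5.4) gives
$$
\mathrm{sd}_*(\Xi_t)\le Ca^2\rho_t(1+n\kappa)\big(|v|+\sqrt n\,\gamma^2\big).
$$
The spectrum of $\Lambda$ lies in $[\lambda_-,\lambda_+]$, where $\lambda_-=(a^2+2n)^{-1}$ and $\lambda_+=a^{-2}$. Thus $\rho_t\le\min(\lambda_+,1/t)$ for all $t$, and $\rho_t\le\lambda_-e^{-t\lambda_-}$ for $t\ge1/\lambda_-$. Hence
$$
\int_0^\infty\rho_t\,dt\le2+\ln(\lambda_+/\lambda_-)\le C\ln n .
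$$
This completes the proof. ∎

### 5.3 End of the proof

By Proposition 5.1, Lemma 4.3 applies to the laws of $U_\theta$, with $b_\theta(u)=\mathbf E[V_\theta|U_\theta=u]$. The resulting path $\omega$ does not depend on $v$. Put
$$
\zeta_\theta=e^{\langle v,\omega_\theta\rangle}/\mathbf Ee^{\langle v,\omega_\theta\rangle}.
$$
All moments of $e^{\langle v,\omega_\theta\rangle}$ and of $b_\theta(\omega_\theta)$ are bounded in $\theta$. By Fubini's theorem, $\zeta$ is absolutely continuous and
$$
\zeta_\theta'=\zeta_\theta\Big(\langle v,b_\theta(\omega_\theta)\rangle-\mathbf E\big[\zeta_\theta\langle v,b_\theta(\omega_\theta)\rangle\big]\Big).
$$
Let $\widetilde{\mathbf E}_\theta$ denote expectation for the law of the chain and $\mathcal N$, reweighted by the normalized density $e^{\langle v,U_\theta\rangle}$. This weight is a function of $U_\theta$. So the conditional Jensen inequality gives
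$$
\mathbf E|\zeta_1-\zeta_0|\le2\int_0^1\inf_{s\in\mathbf R}\widetilde{\mathbf E}_\theta\big|\langle v,V_\theta\rangle-s\big|\,d\theta .
$$
Under the reweighted law, the chain has law $\mathbf Q_{\theta v}$, and $\mathcal N$ is an independent $N(\mu,I)$ vector. By Lemma 4.1[i] and the Cauchy–Schwarz inequality, the infimum is at most $C\,\mathrm{sd}_*\langle v,V_\theta\rangle$. Since $\int_0^1n\kappa\,d\theta\le\ln(1+n)$, Proposition 5.2 yields
$$
\mathbf E|\zeta_1-\zeta_0|\le C(\ln n)^4\big(|v|+\sqrt n\,\gamma^2\big). \tag{5.12}
$$

By gluing conditional distributions, we can realize
$$
\omega_1=S_n+a\mathcal N,\qquad\omega_0=G+a\mathcal N'',
$$
where $\mathcal N$ is independent of the chain, and $\mathcal N''$ is standard Gaussian and independent of $G$. Then
$$
\zeta_1=\frac{d\mathbf Q_v}{d\mathbf P}\,e_{av}(\mathcal N),\qquad\zeta_0=e^{\langle v,G\rangle-\frac n2\langle v,\Gamma v\rangle}\,e_{av}(\mathcal N'').
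$$
Removing the two factors $e_{av}$ costs at most $Ca|v|$ in $L^1$. Replacing $d\mathbf Q_v/d\mathbf P$ with $Z_n(v)$ costs at most $C\sqrt n\gamma^2$, by Lemma 4.1[i]. Thus (5.12) implies (2.1). ∎

## 6 Proof of Theorem 2.2

Write $K=K_{f_0}$, $J=J_{f_0}$ and $s_u=s_{f_0,u}$. For $f\in\Theta(f_0,r)$, put $u=f-f_0$. Let $b=n^{\epsilon/2}$. We may assume that $n$ is large and that $b\,r^{1-d/(2\beta)}$ is smaller than a fixed small constant.

By (B2) and (B3), $\mathrm{TV}(K_f(x,\cdot),K(x,\cdot))\le Cr$. With (B1), this gives
$$
\mathrm{TV}(\pi_f,\pi_{f_0})\le Cr. \tag{6.1}
$$

*Step 1: decomposition by scales.* Let $H=L^2(J\,dt;\mathbf R^{d'})$. Let $H_j$ be the space of piecewise polynomials of degree less than $\beta$ on the dyadic cubes of side $2^{-j}$. Let $\Pi_j$ be the orthogonal projection of $H$ onto $H_j$, with $H_{-1}=\{0\}$ and $\Pi_{-1}=0$.

On each cube, a polynomial $P$ of this degree satisfies $\sup|P|^2\le C2^{jd}\int|P|^2J$. Since $\Pi_j$ acts separately on each cube, it is bounded on $L^\infty$, uniformly in $j$. By Taylor's formula, $\|u-\Pi_ju\|_\infty\le C2^{-j\beta}$. Hence $u_j=(\Pi_j-\Pi_{j-1})u$ satisfies
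$$
\|u_j\|_\infty\le C\min(r,2^{-j\beta}). \tag{6.2}
$$
By the same inequality for polynomials, an orthonormal basis $(\varphi_{jl})_l$ of $H_j\ominus H_{j-1}$ satisfies $\sum_l|\varphi_{jl}|^2\le C2^{jd}$.

Choose $j_n\asymp\ln n$ such that $\bar u=\Pi_{j_n}u$ satisfies $\|u-\bar u\|_\infty\le Cn^{-2}$.

*Step 2: the martingale.* Let $\eta$ be the vector with coordinates $2^{-jd/2}s_{\varphi_{jl}}$, $j\le j_n$. By (2.2), $\|\eta\|_{L^k(K(x,\cdot))}\le C_k\sqrt{\ln n}$ for all $k$ and $x$. Put
$$
\xi(x,y)=\frac1{2b}\Big(\eta\mathbf 1_{\{|\eta|\le b\}}(x,y)-\int\eta\mathbf 1_{\{|\eta|\le b\}}(x,y')K(x,dy')\Big).
$$
Taking $k$ large in the moment bound, we obtain
$$
\sup_x\|\xi-\eta/(2b)\|_{L^4(K(x,\cdot))}\le C_\epsilon n^{-4}. \tag{6.3}
$$
Thus (A2) holds with $\Gamma=\mathbf E\eta\eta^\top/(4b^2)$. By (B2), this matrix is diagonal, and equals $2^{-jd}/(4b^2)$ on level $j$.

Let $v=v(f)$ have the coordinates $2b\,2^{jd/2}\langle u,\varphi_{jl}\rangle_H$. Then
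$$
\langle v,\eta\rangle/(2b)=s_{\bar u},\qquad\langle v,\Gamma v\rangle=\|\bar u\|_H^2 .
$$
By (6.2) and the assumption $\beta>d/2$,
$$
|v|^2\le Cb^2\sum_j2^{jd}\min(r^2,2^{-2j\beta})\le Cb^2r^{2-d/\beta}\le1 .
$$
A function $g(\Gamma)$ with $|g|\le1$ multiplies each $u_j$ by a number in $[-1,1]$. So (2.2), (6.2) and (6.3) give $\gamma(v)\le C_\epsilon\,r\ln n$.

*Step 3: comparison of the experiments.* On the probability space of Theorem 2.1, consider the two families of measures whose densities appear in (2.1). By sufficiency, they are equivalent to $(\mathbf P_{v(f)})$ and to $(N(n\Gamma v(f),n\Gamma))$, respectively. The Le Cam distance between these two experiments is therefore at most
$$
C_\epsilon(\ln n)^4\big(b\,r^{1-d/(2\beta)}+\sqrt n\,r^2\ln^2n\big).
$$

The second experiment is generated by a sufficient statistic of $\mathcal W[nJ]$ with drift $f_0+\bar u$. Replacing this drift with $f$ costs at most $C\sqrt n\,\|u-\bar u\|_H\le Cn^{-3/2}$ in total variation.

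For the first experiment, Taylor's formula gives
$$
\big\|(dK_v/dK)^{1/2}-1-\tfrac12\langle v,\xi\rangle\big\|_{L^2(K(x,\cdot))}\le C\gamma(v)^2 .
$$
By (2.2) and (6.3), $\|\langle v,\xi\rangle-s_u\|_{L^2(K(x,\cdot))}\le C_\epsilon n^{-2}$. In view of (B3), the Hellinger distance between $K_v(x,\cdot)$ and $K_f(x,\cdot)$ is at most $\delta=C_\epsilon r^2\ln^2n$, for every $x$.

By successive conditioning, two chains with these kernels and the same initial law have Hellinger affinity at least $(1-\delta^2/2)^n$. Their total variation distance is thus at most $\sqrt n\,\delta$. The initial laws are compared by (6.1). Collecting the errors proves the theorem for the stationary chain.

*Step 4: a known starting point.* Take $m\asymp\ln n$ as in Section 4, and replace the first $m$ transitions with transitions by $K$. This costs at most $Cmr$ in total variation. In the modified experiment, $(X_m,\dots,X_n)$ is sufficient, and the law of $X_m$ is within $Cr$ of $\pi_f$. We are thus reduced to $\mathcal E_{n-m}$. The randomizations used are conditional distributions, so they are measurable in the starting point.

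Finally, the distance between $\mathcal W[(n-m)J]$ and $\mathcal W[nJ]$ on $\Theta(f_0,r)$ is at most $C\sqrt m\,r$. ∎

## 7 Proof of Theorem 2.3

We adapt the sample splitting argument of Nussbaum [24]. Put $r=n^\epsilon r_n$ with $\epsilon$ small, and let $\delta$ be the bound in Theorem 2.2 for this $r$. Note that
$$
r_n^{1-d/(2\beta)}=\sqrt n\,r_n^2=n^{-(2\beta-d)/(4\beta+2d)} .
$$
We use three observations.

1. Suppose that two experiments share a first stage, which yields an estimator with finitely many values that is within $r$ of $f$ with probability $1-O(1/n)$. Suppose that, given the first stage and the value $g$ of the estimator, their second stages are within $\delta$ on $\Theta(g,r)$. Then the experiments are within $\delta+O(1/n)$ on $\Theta$. To see this, apply the local randomization indexed by $g$.
2. By sufficiency, independent observations $\mathcal W[J_1]$ and $\mathcal W[J_2]$ are together equivalent to $\mathcal W[J_1+J_2]$.
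3. If $J_1,J_2\asymp1$ and $\|J_1-J_2\|_\infty\le Cr$, then $\mathcal W[nJ_1]$ and $\mathcal W[nJ_2]$ are within $C\sqrt n\,r^2$ on $\Theta(g,r)$. Indeed, after centering at $g$ and normalizing the noise, their drifts are $\sqrt{nJ_1}(f-g)$ and $\sqrt{nJ_2}(f-g)$.

Let $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Compute $\hat f$ from the first $n_1$ steps by (B4), and move it to a finite $r_n$-net of $\Theta$. By observation 1 and Theorem 2.2, the remaining steps can be replaced with $\mathcal W[n_2J_{\hat f}]$.

By observation 2, split this experiment into $\mathcal W[c_*n/4]$ and $\mathcal W[n_2J_{\hat f}-c_*n/4]$. The first part is independent of the chain and yields $\tilde f$. Except with probability $O(1/n)$, both estimators are within $r$ of $f$. By observations 1 and 3, we may then replace $J_{\hat f}$ with $J_{\tilde f}$ in the second part.

Now regard $\mathcal W[c_*n/4]$ as the first stage. Given this stage, the first $n_1$ steps of the chain are independent of the remaining white noise. By Theorem 2.2, they can be replaced with $\mathcal W[n_1J_{\tilde f}]$. Merging the last two observations gives $\mathcal G_n$.

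The total error is at most $C\delta$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

## 8 Proofs of Theorems 3.1–3.3

The following lemma provides the preliminary estimator in all the examples.

**Lemma 8.1.** *Assume (B1) and $\beta>d/2$. Let $M_i$ be random measures on $[0,1]^d$ of mass at most $1$, and let $N_i(\varphi)$ be statistics that are linear in $\varphi$. Suppose that both are functions of $(X_{i-1},X_i)$ and that, uniformly in $f$:*

- *the measure $\mathbf E_fM_i$ has a density between $c$ and $C$;*
- *for $|\varphi|\le1$, the variables $d_i=N_i(\varphi)-M_i(\varphi f)$ are martingale differences with bounded moments of every order, and $\mathbf E_f[|d_i|^2|\mathcal F_{i-1}]\le C\,\mathbf E_f[M_i(\varphi^2)|\mathcal F_{i-1}]$.*

*Then (B4) holds.*

**Proof.** Divide $[0,1]^d$ into cubes of side $h\asymp n^{-1/(2\beta+d)}$. On each cube, let $\varphi$ run over the monomials of degree less than $\beta$, rescaled to that cube. Define the polynomial $\hat f$ on the cube by the equations
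$$
\sum_iM_i(\varphi\hat f)=\sum_iN_i(\varphi).
$$

As in Lemma 4.1[i], Azuma's inequality shows that bounded additive functionals of the chain have sub-Gaussian deviations on the scale $\sqrt n$. Since $\beta>d/2$, we have $\sqrt n\ln n=o(nh^d)$. So, except with probability $O(1/n)$, all the Gram matrices of these equations have eigenvalues of order $nh^d$.

By Burkholder's inequality [19, Theorem 2.11], for large $k$,
$$
\mathbf E_f\Big|\sum_id_i\Big|^k\le C_k\big((nh^d)^{k/2}+n\big)\le C_k'(nh^d)^{k/2}.
$$
Now apply Markov's inequality and a union bound over the cubes, and compare $\hat f$ with a Taylor polynomial of $f$. Except with probability $O(1/n)$, this gives
$$
\|\hat f-f\|_\infty\le C\big(h^\beta+n^{\epsilon/2}(nh^d)^{-1/2}\big)\le Cn^{\epsilon/2}r_n .
$$
Hence (B4) holds. ∎

### 8.1 Proof of Theorem 3.1

[i] The $d$-step transition density $k_f(x,y)$ is a product of $d$ translates of $q$, with uniformly bounded shifts. Since $\sqrt q\in H^2$, the density $q$ is bounded and Lipschitz. It is also positive. So $k_f$ is bounded above, is bounded below when $y\in[0,1]^d$, and satisfies $|k_f-k_g|\le C\|f-g\|_\infty$. In particular, (B1) holds.

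Let $\ell=-q'/q$. Extend $u$ by zero outside $[0,1]^d$, and put
$$
s_{f,u}(X_0,X_1)=u(X_0)\,\ell(\eta_1-f(X_0)).
$$
This score is conditionally centered and satisfies (2.2), and $J_f=I(q)\pi_f$. Condition (B3) follows from
$$
\|\sqrt q(\cdot-h)-\sqrt q+h(\sqrt q)'\|_{L^2}\le\tfrac12h^2\|(\sqrt q)''\|_{L^2}.
$$
The bounds on $J_f$ follow from the identity $\pi_f(y)=\int k_f(x,y)\pi_f(dx)$ and from (6.1), whose proof does not use those bounds.

Finally, apply Lemma 8.1, with $M_i$ the restriction of $\delta_{X_{i-1}}$ to the cube and $N_i(\varphi)=\varphi(X_{i-1})\eta_i$.

[ii] We use a decision problem of the type introduced by Brown and Zhang [6]. Fix a large $M$, and divide $[0,1]^d$ into $N\sim Mn$ equal cubes. Let $\varphi_j$ be a fixed smooth bump, bounded by $1$, rescaled to the $j$th cube. Put
$$
f_\sigma=\delta\sum_{j\le N}\sigma_j\varphi_j,\qquad\sigma_j=\pm1,\qquad\delta=c_1N^{-1/2}.
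$$
Since $\beta\le d/2$, we have $f_\sigma\in\Theta(0,n^{-1/2})$ for a small $c_1$ that does not depend on $M$. Give the signs the uniform prior. Call an estimate $\hat\sigma\in\{-1,1\}^N$ successful if $\sum_j\hat\sigma_j\sigma_j>0$.

Both Gaussian experiments contain a white noise observation of precision at least $cn$. From it, the signs can be estimated independently, with $\mathbf E[\hat\sigma_j\sigma_j]\ge c\,\delta\sqrt{n/N}$. By the central limit theorem, the probability of success is at least
$$
\tfrac12+cM^{-1/2}-o(1). \tag{8.1}
$$

In the autoregression, replace the initial law with $\pi_0$; by (6.1), this costs $O(\delta)$. The likelihood then factorizes over the cubes. So the signs are independent given the data, with posterior means $b_j$, say.

The quantity $\mathbf E|b_j|$ is the total variation distance between the laws of the data given $\sigma_j=1$ and given $\sigma_j=-1$. The corresponding kernels differ only on the $j$th cube, and there by at most $C\delta$. The expected number of visits to that cube is at most $Cn/N$. Hence $\mathbf E|b_j|\le C\delta n/N$.

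By the Berry–Esseen theorem, the posterior probability of success of any estimate is at most $\frac12+C(1+\sum_j|b_j|)/\sqrt N$. Its expectation is at most
$$
\tfrac12+C\delta n/\sqrt N+o(1)\le\tfrac12+CM^{-1}+o(1).
$$
For large $M$, this falls short of (8.1) by a positive constant. The Le Cam distance bounds differences of Bayes risks, so [ii] follows. ∎

### 8.2 Proof of Theorem 3.2

Take as states the path segments over unit time intervals. The additional initial segment does not affect the conclusion, by the argument in Step 4 of Section 6.

The transition densities $k^f_t$ of the diffusion obey Gaussian upper and lower bounds, uniformly in $f$ [2]. Their gradients in the starting point obey a Gaussian upper bound with an extra factor $t^{-1/2}$ [14]. This gives (B1) and $c\le\pi_f\le C$. Duhamel's formula gives
$$
|k_1^f-k_1^g|\le C\|f-g\|_\infty\int_0^1t^{-1/2}dt .
$$
Together with (6.1), this shows that $\|\pi_f-\pi_g\|_\infty\le C\|f-g\|_\infty$.

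Put $s_{f,u}=\int_0^1\langle u(x_t),dx_t-f(x_t)dt\rangle$. Itô's isometry gives $J_f=\pi_f$, and the Burkholder–Davis–Gundy inequality in Euclidean space gives (2.2). With $u=g-f$, Girsanov's theorem gives
$$
(dK_g/dK_f)^{1/2}=\exp\Big\{\tfrac12s_{f,u}-\tfrac14\int_0^1|u(x_t)|^2dt\Big\}.
$$
Since $s_{f,u}$ is sub-Gaussian on the scale $\|u\|_\infty$, condition (B3) follows.

Lemma 8.1 applies with $M_i(\varphi)=\int_{i-1}^i\varphi(x_t)dt$ and $N_i(\varphi)=\int_{i-1}^i\varphi(x_t)dx_t$. ∎

### 8.3 Proof of Theorem 3.3

[i] Let the chain jump at the times of an independent Poisson process of rate $1$. Observe the resulting process $(x_t)$ on $[0,n]$, and take unit path segments as states. The unknown function now has $2d$ variables. Condition (B1) holds because $f$ is bounded below. Put
$$
s_{f,u}=\sum_{\text{jumps }t\le1}\frac uf(x_{t-},x_t)-\int_0^1\!\!\int u(x_t,y)\,dy\,dt .
$$
This is a compensated sum, and $J_f(x,y)=\pi_f(x)/f(x,y)$. The bounds on $J_f$ follow as in Section 8.1.

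For $u=g-f$, the compensator vanishes, and $dK_g/dK_f$ is the product of the factors $1+u/f$ over the jumps. The number of jumps has all exponential moments, so (2.2) and (B3) hold.

Lemma 8.1 applies with $M_i(\varphi)=\int_{i-1}^i\int\varphi(x_t,y)\,dy\,dt$, and with $N_i(\varphi)$ the sum of $\varphi(x_{t-},x_t)$ over the jumps in $(i-1,i]$. Thus Theorem 2.3 holds for the jump process.

It remains to compare $n$ steps with a Poisson number $\nu$ of steps, which we do as in [22]. The jump times are ancillary. In either direction, discard the surplus steps, or simulate the missing ones from an estimator $\hat f\in\Theta$ based on the time interval $[0,n/4]$. Given the data, this costs at most $C|\nu-n|^{1/2}\|\hat f-f\|_\infty$ in total variation, by the Hellinger bound of Section 6. The total error is $O(n^{1/4+\epsilon}r_n)+o(1)$, where $r_n=n^{-\beta/(2\beta+2d)}$. It tends to zero for small $\epsilon$.

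[ii] Repeat this proof with $f$ and $u$ depending on $y$ only. It shows that the sample is asymptotically equivalent to $\mathcal G_n$ with $J_f=1/f$, provided that $\beta>d/2$.

The experiment (3.1) splits into two independent halves, each of which has an estimator satisfying (B4). On $\Theta(g,r)$,
$$
\sqrt f-\sqrt g=\frac{f-g}{2\sqrt g}+O(r^2),
$$
so (3.1) is within $C\sqrt n\,r^2$ of $\mathcal W[n/g]$. The argument of Section 7 therefore shows that (3.1) is asymptotically equivalent to the same $\mathcal G_n$. ∎
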